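# Quantum Homogeneous Spaces from Finite Buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbb G_q$, $0<q<1$, be the $q$-deformation of a simply connected compact simple Lie group. The equivariant maps from a quantum homogeneous space of $\mathbb G_q$ to the quantum flag manifold form a chamber system with panels of bounded size. We show that it is a Tits building when all panels attain the bound, and that every finite building with these parameters comes from a unique minimal space. If $q^{-2}$ is a prime power, this gives in every Lie type an ergodic action on a type III von Neumann algebra which has finite covolume and is not induced from a proper Levi subgroup.

## Introduction

In [DeC], De Commer obtains quantum homogeneous spaces of $\mathbb G_q$ from highest weight modules over modified enveloping algebras, and proves that their von Neumann algebras are finite sums of type I factors. This approach has since been connected with quantum flag manifolds [DN, Hos] and quantum symmetric spaces [DM]. These examples deform classical spaces. For $SU_q(2)$ there are many others, classified by weighted graphs [DY2], and they can be induced to higher rank from Levi subgroups. The question is what else exists in higher rank.

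We exhibit a new class, present in every Lie type, and determine it completely. Call *flag* of a quantum homogeneous space $A$ an equivariant $*$-homomorphism $\mathrm{Pol}(\mathbb G_q/T)\to A$. Two flags are *$r$-adjacent* if they agree on the partial flag manifold of the simple root $\alpha_r$. For $q=1$, the flags of $G/T$ form the Coxeter complex. For $q<1$, an $r$-adjacency class turns out to have at most $q^{-(\alpha_r,\alpha_r)}+1$ elements. We call $A$ *saturated* if it has a flag and this bound is always attained.

Our main result, Theorem 4.5, is a bijection
$$\left\{\begin{matrix}\text{saturated quantum homogeneous}\\ \text{spaces generated by their flags}\end{matrix}\right\}\longleftrightarrow\left\{\begin{matrix}\text{finite buildings of the type of }\mathbb G_q\\ \text{with parameters }q^{-(\alpha_r,\alpha_r)}\end{matrix}\right\}.$$
With the usual normalization, such buildings exist in all types when $q^{-2}$ is a prime power. For $SU_q(3)$ they are the projective planes of order $q^{-2}$, Desarguesian or not. Hence a classification of the homogeneous spaces of $SU_q(3)$ for all $q$ would include one of finite projective planes.

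By Theorem 5.1, these spaces have finite covolume, are not induced from proper Levi subgroups, and are of type III. Their spectral multiplicities are values of Lusztig's $q$-analogue of the zero weight multiplicity.

Affine buildings of type A were used by Jones [Jon] and McGovern [McG] to construct module categories for undeformed webs in positive characteristic. Our module categories are unitary, and we use no presentation by webs. The rank one input comes from [DY2]. Our coefficient systems are in the spirit of the sheaves on buildings of Ronan and Smith [RS], and their inductive construction resembles that of Braden and MacPherson [BM]. The set of simple objects was suggested by Soulé's fundamental domain for Chevalley groups over $\mathbb F_n[t]$ [Sou].

Two questions are left open:

- we do not classify the spaces which are not saturated;
- we do not decide whether our von Neumann algebras are factors.

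Section 1 introduces flags and treats rank one. Section 2 defines coefficient systems and reduces their classification to an extension problem, which is solved in Section 3. Section 4 proves the main theorem, and Section 5 studies the resulting spaces. Appendix A collects the facts on module categories that we use.

## 1. Flags in quantum homogeneous spaces

Let $\mathfrak g$ be a complex semisimple Lie algebra, with simple roots $\alpha_r$ $(r\in I)$, fundamental weights $\omega_r$, weight lattice $P$, root lattice $Q$ and Weyl group $W$. Put
$$\rho=\sum_r\omega_r,\qquad \nu_r=(\nu,\alpha_r^\vee),\qquad n_\alpha=q^{-(\alpha,\alpha)},\qquad n_r=n_{\alpha_r}.$$
We take $U_q(\mathfrak g)$ as in [DeC], so that $\Delta(X_r^\pm)=X_r^\pm\otimes K_{\alpha_r}+K_{\alpha_r}^{-1}\otimes X_r^\pm$.

For $J\subseteq I$, let $U_J$ be generated by all $K_\omega$ and the $X_r^\pm$ with $r\in J$. Let $\mathcal C_J$ be its category of finite-dimensional unitary modules with weights in $P$, and put $\mathcal C=\mathcal C_I$. We write $Y[\nu]$ for a weight space and $\mathrm{wt}(Y)$ for the set of weights. For irreducible $Y$, the orthocomplement of the lowest weight space is denoted by $Y^\circ$.

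A quantum homogeneous space $A$ corresponds to a right $\mathcal C$-module category $\mathcal M$ with a simple object $o$. See Appendix A, also for the partial trace $\mathrm{tr}$ and the costs of edges.

**Definition 1.1.** A *flag* $c$ of $A$ is an equivariant unital $*$-homomorphism $\mathrm{Pol}(\mathbb G_q/T)\to A$. Equivalently, it is a module $*$-functor $L^c\colon\mathcal C_\emptyset\to\mathcal M$ with $L^c(V)=o\otimes V$ for $V\in\mathcal C$. Two flags are *$r$-adjacent* if their functors agree on all $U_r$-linear maps between objects of $\mathcal C$. The equivalence classes are the *$r$-panels* of the chamber system $\mathrm{Fl}(A)$.

With $L^c_\nu=L^c(\mathbb C_\nu)$ we have $L_0^c=o$ and
$$L^c_\nu\otimes V\cong\bigoplus_\gamma V[\gamma]\otimes L^c_{\nu+\gamma}.\tag{1.1}$$
If $p$ projects onto a vector of weight $\nu$, then $\mathrm{tr}\,L^c(p)=q^{2(\nu,\rho)}$.

Let $p_\lambda$ be the highest weight projection of $V_\lambda$. The images of the Plücker generators of $\mathrm{Pol}(\mathbb G_q/T)$ [Sto] are the coefficients of the $L^c(p_{\omega_r})$. These operators are multiples of partial traces of $L^c(p_\rho)$. Hence *a flag is determined by $L^c(p_\rho)$*.

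Let for the moment $\mathfrak g=\mathfrak{sl}_2$, $P=\mathbb Z$ and $n=q^{-2}$. The defining relations of the standard Podleś sphere [Pod] say that a flag is the same as a projection in $\mathrm{End}(o\otimes V_1)$ of trace $q$. We note that the invariant unit vector of $V_1\otimes V_1$ has a coefficient of modulus $(n+1)^{-1/2}$ at $v_+\otimes v_-$.

Let $\pi$ be a set of $n+1$ elements. Join rays indexed by $\pi$ at a common origin $o$, giving outward edges cost $q$ and inward edges cost $q^{-1}$. Since $(n+1)q=q+q^{-1}$, this star defines a module category $\mathcal S_\pi$. Each $c\in\pi$ gives a flag, and $L^c_k$ is the $k$-th vertex of its ray for $k\geq0$.

The corresponding algebra contains only integer spins. So for general $\mathfrak g$ and $|\pi|=n_r+1$, we may regard it as a homogeneous space of the Levi subgroup of type $r$. We again write $\mathcal S_\pi$ for the associated $\mathcal C_r$-module category.

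**Lemma 1.2.** *The following hold in $\mathcal S_\pi$.*

1. *If $k=\nu_r>0$, then*
$$L^c_{s_r\nu}\cong\bigoplus_{c'\neq c}L^{c'}_\nu\ \oplus\ \bigoplus_{j=1}^{k-1}\big(L^c_{\nu-j\alpha_r}\big)^{\oplus(n_r-1)}.\tag{1.2}$$
2. *If $Y\in\mathcal C_r$ is irreducible and $\dim Y>1$, the subobjects $L^c(Y^\circ)$, $c\in\pi$, span $o\otimes Y$. If $\dim Y=2$, they are mutually orthogonal.*
3. *Let $Y$ have highest weight $\alpha_r$, and let $v_0\in Y[0]$ be a unit vector. The isometries $L^c(v_0)$ span $\mathcal S_\pi(o,o\otimes Y)$ and have mutual inner products $-1/n_r$.*

*Proof.* We may take $\mathfrak g=\mathfrak{sl}_2$. Induction on $k$ gives
$$o\otimes V_k\cong\bigoplus_{c'}L_k^{c'}\oplus(o\otimes V_{k-2})^{\oplus n}.$$
Comparison with (1.1) yields (1).

The projections $e_c=L^c(p_1)$ sum to $1$. Inside $o\otimes V_1\otimes V_{k-1}$, the subobject $L^c_{-k}$ is annihilated by $e_c\otimes1$. So these subobjects have zero intersection, which gives (2).

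The isometries $L^c(v_+\otimes v_-)$ are mutually orthogonal, and have a common invariant component of squared norm $1/(n+1)$. This gives the inner products in (3). The span has dimension $n$, and is therefore everything. ∎

**Lemma 1.3.** *An $r$-panel $\pi$ of $\mathrm{Fl}(A)$ has at most $n_r+1$ elements. In case of equality, there is a module $*$-functor $\mathcal S_\pi\to\mathcal M$ carrying the flags of $\mathcal S_\pi$ to those in $\pi$.*

*Proof.* First let $\mathfrak g=\mathfrak{sl}_2$, and put $[2]=q+q^{-1}$. All costs are at least $1/[2]>q/2$, so a projection of trace $q$ is minimal.

Suppose that its range occurs more than once in $o\otimes V_1$. Let $\kappa_1\le\kappa_2$ be the two smallest costs of edges to this object. Then
$$\kappa_1\le q,\qquad \kappa_1+\kappa_2\le[2],\qquad \kappa_1^{-1}+\kappa_2^{-1}\le[2].$$
The first and last inequalities give $\kappa_2\geq q^{-1}$. Adding the last two then forces $\kappa_1=q$ and $\kappa_2=q^{-1}$. So only one projection with this isomorphism class of range has trace $q$.

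Distinct flags therefore have non-isomorphic $L^c_1$. Their projections are orthogonal, so there are at most $[2]/q=n+1$ of them.

In case of equality, $o\otimes V_1=\bigoplus_cL^c_1$. Apply the same argument inductively to $L^c_k\otimes V_1=L^c_{k+1}\oplus L^c_{k-1}$. For $k\ge1$, we find that $L^c_k$ is simple and has exactly one edge of cost $q^{-1}$, leading to $L^c_{k-1}$. The vertex $o$ has no such edge, so following these edges recovers $k$ and $c$. Thus the graph is the star, and $\mathcal M\simeq\mathcal S_\pi$.

For general $\mathfrak g$, consider the category with the objects of $\mathcal C_r$ whose morphisms are generated by the $L^c(f)$, $c\in\pi$. It is a $\mathcal C_r$-module category. Indeed, each $Y\in\mathcal C_r$ is a summand of some $V\in\mathcal C$, and $L^c(f\otimes1_Y)$ is a compression of $L^c(f)\otimes1_V$ by isometries independent of $c$.

We obtain a homogeneous space of the Levi subgroup which is generated by $|\pi|$ distinct flags. The centre of the Levi subgroup acts trivially on it, so the first case applies. ∎

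## 2. Coefficient systems on buildings

We view buildings as chamber systems with a $W$-valued distance $\delta$, see [AB]. A building $\mathscr B$ of type $W$ is *admissible* if each $r$-panel has $n_r+1$ chambers. We fix such a building.

**Notation 2.1.** The *cone* $X$ is the set of pairs $(\nu,F)$, where $\nu\in P^+$ and $F$ is a residue of type $\{r\mid\nu_r=0\}$. We also write $(\nu,c)$ for this pair when $c\in F$, and put $o=(0,\mathscr B)$.

Call $\Omega\subseteq P$ *closed* if, together with any $\nu$ with $\nu_r<0$, it contains $\nu+\alpha_r,\dots,s_r\nu$. By induction on height, a closed set containing the lowest weight of an irreducible $U_J$-module contains all its weights. If a closed set is enumerated by increasing norm, and for equal norm by decreasing height, then all initial segments are closed.

**Definition 2.2.** A *system* $E$ on a closed set $\Omega$ assigns a finite-dimensional Hilbert space $E_c(\nu)$ to each $c\in\mathscr B$ and $\nu\in\Omega$. For $\mathrm{wt}(Y)\subseteq\Omega$, put
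$$E_c(Y)=\bigoplus_\nu Y[\nu]\otimes E_c(\nu).$$
The system further assigns to $r$-adjacent $c,c'$ unitary *transport* maps $E_c(Y)\to E_{c'}(Y)$, natural in such $Y\in\mathcal C_r$. We require the following.

- **(S1)** On each panel $\pi$, these data are unitarily isomorphic to those given by $E_c(\nu)=G(L^c_\nu)$, for a $*$-functor $G$ from $\mathcal S_\pi$ to Hilbert spaces. Here transport is the identity of $G(o\otimes Y)$.
- **(S2)** For $Y\in\mathcal C_J$ with weights in $\Omega$, transport along a $J$-gallery depends only on its end points.

Morphisms are families of linear maps commuting with transport.

For a $J$-residue $R$ and $Y$ as in (S2), we identify the $E_c(Y)$, $c\in R$, with one space $E_R(Y)$. We drop the subscript when $R=\mathscr B$. Families preserved by transport are called *parallel*.

If $V\in\mathcal C$, the *twist* $Y\mapsto E_c(Y\otimes V)$ is a system on any closed $\Omega'$ with $\Omega'+\mathrm{wt}(V)\subseteq\Omega$. For (S1), use the functor $G(\,\cdot\otimes V)$.

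All of this also applies over a $J$-residue, with $U_J$ in place of $U_q(\mathfrak g)$. Cosets of the root lattice of $J$ do not interact, and on each of them $U_J$ can be replaced by its semisimple part.

For $x=(\nu,F)\in X$, the space $E(x)=E_F(\mathbb C_\nu)$ is well defined.

**Theorem 2.3.** *The functor $E\mapsto(E(x))_x$ is an equivalence between systems on $\Omega$ and families of finite-dimensional Hilbert spaces indexed by the $x=(\nu,F)\in X$ with $\nu\in\Omega$.*

We write $E^x$ for the simple system corresponding to $x$.

In rank one, the functor is full and essentially surjective by (S1), and faithful by Lemma 1.2(2). In general, we will add one weight at a time.

Let $V\in\mathcal C$ be irreducible with lowest weight $\mu\ne0$, and let $E$ be a system on $\mathrm{wt}(V)\setminus\{\mu\}$. Call the type $r$, and the $r$-panels, *active* if $\mu_r<0$. Over an active panel $\pi$, the rank one case extends $E$ uniquely to $\mathrm{wt}(V)$. This gives a space $E_\pi(V)$ with coisometries $p_c\colon E_\pi(V)\to E_c(V^\circ)$, which are jointly injective by Lemma 1.2(2).

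**Definition 2.4.** A *section* is a family $\xi_c\in E_c(V^\circ)$ which is parallel along inactive panels, and has the form $\xi_c=p_c\xi_\pi$ on each active panel $\pi$. We write $\Gamma$ for the space of sections.

**Proposition 2.5.** *For each active panel $\pi$, the map $\Gamma\to E_\pi(V)$, $\xi\mapsto\xi_\pi$, is bijective. Moreover, $\|\xi_\pi\|$ is independent of $\pi$.*

*Proof of Theorem 2.3, assuming Proposition 2.5.* It suffices to compare finite closed sets $\Omega\setminus\{\mu\}$ and $\Omega$. An irreducible $U_J$-module with weights in $\Omega$ can contain $\mu$ only as its lowest weight, and then $J\subseteq S=\{r\mid\mu_r\le0\}$. So the extension problem splits over the $S$-residues. It involves only the weights of the irreducible $U_S$-module with lowest weight $\mu$.

If $\mu$ is dominant, an extension is thus a free choice of one Hilbert space for each $S$-residue, as required. Otherwise we may assume $S=I$ and $\Omega=\mathrm{wt}(V)$, and we must show that restriction is an equivalence.

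Give $\Gamma$ the norm of Proposition 2.5, and let $E_c(\mu)$ be the kernel of the coisometry $\Gamma\to E_c(V^\circ)$. Then $E_c(V)\cong\Gamma$. On active panels use the transport of the rank one extension, and on inactive panels use the identity of $E_c(\mu)$. Transport on $V$ becomes the identity of $\Gamma$. Every new irreducible $U_J$-module is a summand of $V$, so (S2) holds.

For any extension, the composite $E(V)\to\Gamma\to E_\pi(V)$ is unitary, so $E(V)=\Gamma$. A morphism of restricted systems acts on sections, and agrees on each active panel with its rank one extension. It therefore extends uniquely. ∎

## 3. The extension problem

We prove Proposition 2.5 by induction on the rank, and then on $\|\mu\|$. Rank one is clear. By the reduction above, we may use Theorem 2.3 over all proper residues. Over $\mathscr B$, we may add any weight which is not antidominant or is shorter than $\mu$.

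Suppose first that $\mu=\mu'+\mu''$ with $\mu',\mu''$ non-zero and antidominant. For the corresponding irreducible modules, write
$$V'\otimes V''=V\oplus Y.$$
Let $E'$ be the twist of $E$ by $V''$. It is a system on $\mathrm{wt}(V')\setminus\{\mu'\}$, and its space of sections $\Gamma'$ satisfies the proposition. Over a proper residue $R$ containing a panel active for $\mu'$, uniqueness of extensions gives
$$E'_R(V')=E_R(V)\oplus E(Y).\tag{3.1}$$

**Lemma 3.1.** *Proposition 2.5 holds in rank at least four. It holds in rank three if $-\mu$ is not fundamental, or if $E$ extends to $\mathrm{wt}(V)$.*

*Proof.* Fix an active type $r$. Put $\mathscr E_c=E_\pi(V)$, where $\pi$ is the $r$-panel of $c$. For $t$-adjacent chambers, identify these spaces by extending $E$ over their $\{r,t\}$-residue. This gives a unitary local system $\mathscr E$ on the chamber graph.

By the rank two case, sections are the parallel families of $\mathscr E$. So the proposition holds exactly when $\mathscr E$ has trivial holonomy. This is so if $E$ extends.

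In rank at least four, $E$ extends over all $\{r,t,t'\}$-residues. Hence the holonomy is trivial on every residue of rank two. It is then trivial, since buildings are simply $2$-connected.

If $-\mu$ is not fundamental, choose $r$ active for $\mu'$. By (3.1), $\mathscr E$ is a summand of the local system of $E'$, which is trivial. ∎

**Lemma 3.2.** *Proposition 2.5 holds in rank two if $-\mu$ is not fundamental.*

*Proof.* Let $v'$ be the lowest weight vector of $V'$, and let $\phi\colon V'\otimes V''\to V'^\circ\otimes V''$ be the projection. It is $U_t$-linear when $\mu'_t=0$.

For $u$ of weight $\gamma$, one of the two braidings sends $v'\otimes u$ to $q^{\pm(\mu',\gamma)}u\otimes v'$. On the irreducible module $V$, this braiding is a multiple of an isometry. Hence
$$0\neq v'\otimes u\in V\quad\Longrightarrow\quad(\mu',\gamma-\mu'')=0.\tag{3.2}$$

The maps $E_c(\phi)$ induce a map $\Gamma\oplus E(Y)\to\Gamma'$, compatible with (3.1) on the panels active for $\mu'$. So $E(Y)$ embeds isometrically, and $\Gamma$ embeds in its orthocomplement $\Gamma_0$. Moreover, $\Gamma_0\to E_\pi(V)$ is unitary on those panels. There are two cases.

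*Case 1: we can choose $\mu'$ with the same active types as $\mu$.* By (3.2), $\phi$ is injective on $V^\circ$. For $\xi'\in\Gamma_0$, put $\xi_c=p_c\xi'_\pi$, with $\pi\ni c$ active. Since $E_c(\phi)\xi_c=\xi'_c$, this vector is independent of $\pi$ and is parallel along inactive panels. Thus $\Gamma=\Gamma_0$, and we are done.

*Case 2: $\mu'=-\omega_r$ and $\mu''=-\omega_s$ with $r\neq s$.* Write $V=V_*\oplus b$ as a $U_s$-module, where $b$ is the two-dimensional summand containing the lowest weight. By (3.2), the kernel of $\phi|_V$ is $b$. On an $s$-panel $\pi$, Lemma 1.2(2) gives
$$E_\pi(V)=E_\pi(V_*)\oplus\bigoplus_{c\in\pi}E_c(b^\circ).$$
Given $\xi'\in\Gamma_0$, define $\xi_c$ using the $r$-panels. As in Case 1, its $V_*$-components are parallel along $s$-panels. The other components are unconstrained, so again $\Gamma=\Gamma_0$.

Hence all $r$-panels induce the same inner product on $\Gamma$. By symmetry, so do all $s$-panels. It remains to compare the two.

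Write the second as $\langle\,\cdot\,,\Theta\,\cdot\,\rangle$ in terms of the first, and take adjoints for the first. For an $s$-panel $\pi$, let $a_\pi\colon\Gamma\to E_\pi(V_*)$ and $a_c\colon\Gamma\to E_c(b^\circ)$ be the component maps. Then
$$\Theta=a_\pi^*a_\pi+\sum_{c\in\pi}a_c^*a_c .$$
Each map $(a_\pi,a_c)$ is a coisometry, so $\Theta a_\pi^*=a_\pi^*$. A section killed by all $a_\pi$ has zero image in $\Gamma'$, and hence vanishes. So the ranges of the $a_\pi^*$ span $\Gamma$, and $\Theta=1$. ∎

We are left with fundamental modules $V$ in ranks two and three.

If the diagram is disconnected, $\mathscr B$ is a product, and all weights of $V$ are supported on one factor. By (S2), $E$ is pulled back from that factor, and the induction applies.

For connected diagrams, the possibilities are as follows.

| Fundamental module $V=V_\lambda$ | Dominant weights | Treated in |
|---|---|---|
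| minuscule | $\lambda$ | Lemma 3.3 |
| $C_3$, $\lambda=\omega_3$ | $\omega_3,\ \omega_1$ | Lemma 3.3 |
| $B_2,B_3,G_2$, $\lambda$ a short root | $\lambda,\ 0$ | Lemmas 3.3, 3.4 |
| $B_3$, $\lambda=\omega_2$ | $\omega_2,\ \omega_1,\ 0$ | Lemma 3.5 |
| $C_3$, $\lambda=\omega_2$ | $\omega_2,\ 0$ | Lemma 3.5 |
| $G_2$, adjoint | $\omega_2,\ \omega_1,\ 0$ | Lemma 3.6 |

By induction, $E$ is a direct sum of systems $E^x$. In the first three rows we treat these summands separately.

**Lemma 3.3.** *Let $x=(\nu,F)$ with $\nu\in\Omega=\mathrm{wt}(V_\lambda)$. Suppose that some $J\neq I$ contains the type of $F$ and the support of $\lambda-\nu$. Then there is a system $E$ on $\Omega$ with $E(x)\ne0$. If $\nu=\lambda$, it can be chosen supported on $W\lambda$, with $\dim E(V_\lambda)=1$.*

*Proof.* Let $R\supseteq F$ be the $J$-residue, and let $\Phi=\Omega\cap(\lambda+\sum_{j\in J}\mathbb Z\alpha_j)$. Let $E^0$ be the simple system over $R$ on $\Phi$ belonging to $x$.

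For a chamber $c$, let $\bar c$ be its projection onto $R$, and put $w=\delta(\bar c,c)$. Define
$$E_c(\gamma)=\begin{cases}E^0_{\bar c}(w\gamma),&w\gamma\in\Phi,\\0,&\text{otherwise}.\end{cases}$$
Let $\sigma_w\colon Y[\gamma]\to Y[w\gamma]$ be the polar part of Lusztig's operator $T_w$ [Jan, Chapter 8]. For $Y\in\mathcal C$ with weights in $\Omega$, the $\sigma_w$ identify all $E_c(Y)$ with $E_R^0(\bigoplus_{\gamma\in\Phi}Y[\gamma])$. We check that on each $r$-panel these identifications come from transport satisfying (S1). There are two possibilities.

If the panel projects bijectively onto a $j$-panel of $R$, then $w$ is constant on it and $w\alpha_r=\alpha_j$. In this case $T_w$, and hence $\sigma_w$, intertwines the actions of $U_r$ and $U_j$. So (S1) is inherited from $E^0$.

Otherwise $\bar c$ is constant on the panel. One chamber $c$ has distance $w$ from it, and the others have distance $ws_r>w$. The root $w\alpha_r$ is positive and not supported on $J$. So each $\gamma\in w^{-1}\Phi$ is the top of its $r$-string in $\Omega$.

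Then $T_r\colon Y[s_r\gamma]\to Y[\gamma]$ is a multiple of a unitary, and $\sigma_{ws_r}=\sigma_w\sigma_r$ there. On this string we obtain the system of a functor supported at the simple object $L^c_\gamma$.

Every irreducible $U_{J'}$-module with weights in $\Omega$ occurs in some $Y$ as above, so (S2) follows. For the last assertion, take $R=F$. ∎

For $C_3$ with $\lambda=\omega_3$ and $\nu=\omega_1$, the lemma applies with $J=\{2,3\}$.

**Lemma 3.4.** *Let $\mathfrak g$ be of type $B_l$ or $G_2$, and let $V$ have the dominant short root as highest weight. Then there is a system on $\mathrm{wt}(V)$ with $E(o)=\mathbb C$ which vanishes on the positive roots.*

*Proof.* Let $\alpha_a$ be the short simple root, and put $n=n_a$. View $\mathscr B$ as a dual polar space or a generalized hexagon, whose points are the residues of type $I\setminus\{a\}$. Lines have $n+1$ points, and each line has a unique point nearest to any given point.

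Let $H$ be the space of functions on points with sum zero on every line. It is the isotypic component in $\ell^2(\mathscr B)$ of the Hecke algebra character which is $-1$ on the short generator and $n_r$ on each long generator.

We use the standard formula for the idempotent of such a character [GP, Chapter 8]. It shows that $H$ is spanned by unit vectors $\eta_z$, the normalized projections of the points $z$, with
$$\langle\eta_z,\eta_{z'}\rangle=(-1/n)^{\mathrm{dist}(z,z')}.$$
It also shows that $\dim H$ is the quotient of the Poincaré polynomial of $W$ at $(n,n_r)$ by its value at $(n^{-1},n_r)$. Thus
$$\dim H=\begin{cases}1+(n-1)(1+n^2+\dots+n^{2l-2})&\text{for }B_l,\\ 1+(n-1)(1+n^3+n^4)&\text{for }G_2.\end{cases}$$

For a point $z$ on a line $\ell$, let $H(z,\ell)$ consist of the combinations of the $\eta_{z'}$, $z'\in\ell\setminus\{z\}$, whose coefficients sum to zero. It has dimension $n-1$. It is orthogonal to $\eta_y$ whenever $z$ is the point of $\ell$ nearest to $y$.

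For $G_2$, let $\alpha_r$ be the long simple root. For $c=(z,\ell)$, put
$$\begin{aligned}E_c(0)&=\mathbb C\eta_z,&E_c(-\alpha_a-\alpha_r)&=\bigoplus_{\ell'\ni z,\ \ell'\neq\ell}H(z,\ell'),\\ E_c(-\alpha_a)&=H(z,\ell),&E_c(-2\alpha_a-\alpha_r)&=\bigoplus_{z'\in\ell\setminus\{z\}}E_{(z',\ell)}(-\alpha_a-\alpha_r).\end{aligned}$$
All summands are orthogonal, and by dimension they fill $H$.

For $B_l$, the same count gives $H=\mathbb C\eta_z\oplus\bigoplus_{\ell\ni z}H(z,\ell)$, and likewise in each residue. A chamber is a flag $Y_1\subset\dots\subset Y_l$ of the polar space, and points are maximal subspaces. Let $H_Y$ be the span of the $\eta_z$ with $z\supseteq Y$, and let $Y_0$ be the empty subspace. With $\pm\varepsilon_j$ the short roots, put
$$E_c(0)=\mathbb C\eta_{Y_l},\qquad E_c(-\varepsilon_j)=H_{Y_{j-1}}\ominus H_{Y_j}.$$
The decomposition just given shows that $H_{Y_{j-1}}\ominus H_{Y_{j+1}}$ is the orthogonal sum of the $H_{Y_j}\ominus H_{Y_{j+1}}$ over all intermediate $Y_j$.

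In both cases all $E_c(V)$ are identified with $H$, which defines transport satisfying (S2). Condition (S1) is clear on strings with one weight. On strings with two or three weights, it follows from Lemma 1.2(2) and (3) respectively. ∎

In rank three, these lemmas settle the first three rows of the table, by Lemma 3.1.

In rank two, we must also check that $\dim\Gamma\le\dim E(V)$. In both constructions, every non-dominant weight in the support is extremal. So Lemma 1.2(2) shows, by descending induction on weights, that a section is determined by its dominant components. These form a scalar in Lemma 3.3, and a function in $H$ in Lemma 3.4. This gives the bound.

For the last three rows, write $\mu=-\omega_r$. Let $a$ be the minuscule node of $B_3$ or $C_3$, or the short node of $G_2$. Then $\mu=2\mu'+\alpha_a$, where $\mu'=-\omega_a$.

Let $V'$ have lowest weight $\mu'$. Let $b\subseteq V'$ be spanned by the vectors $b_-$ and $b_+$ of weights $\mu'$ and $\mu'+\alpha_a$. The $U_a$-singlet in $b\otimes b$ generates a copy of $V$ in $V'\otimes V'$, and we let $e$ be the projection onto it. The space $Z=(b\otimes b)^\perp$ is the sum of all weight spaces except those at $2\mu'$, $\mu$ and $\mu+\alpha_a$.

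The projection $\phi$ onto $V'^\circ\otimes V'$ is injective on $V$. Indeed, its kernel is stable under lowering operators and does not contain the singlet.

We have $\mathrm{wt}(V'\otimes V')=\mathrm{wt}(V)\cup W(2\mu')$. Extend $E$ to all these weights except $\mu$ and $2\mu'$. Its twist by $V'$ is defined on $\mathrm{wt}(V'\ominus b)$, and extends uniquely to a system $E'$ on $\mathrm{wt}(V')$. Put $\mathscr H=E'(V')$.

Over residues of type $I\setminus\{a\}$, we can also extend $E$ to $\mu$. By uniqueness, this gives coisometries
$$p'_c\colon\mathscr H\to E'_c(V'^\circ)=E_c(V'^\circ\otimes V'),$$
which are parallel along all panels not of type $a$. On an $a$-panel $\pi$, Lemma 1.2(2) gives
$$\mathscr H=E_\pi(Z)\oplus\bigoplus_{c\in\pi}E_c(b_+\otimes b).\tag{3.3}$$

**Lemma 3.5.** *Proposition 2.5 holds for $\mu=-\omega_2$ in types $B_3$ and $C_3$.*

*Proof.* Let $t$ be the third node. Extending $E$ over the $\{a,r\}$-residues gives unitaries $j_c\colon E_c(V'\otimes V')\to\mathscr H$, parallel along $a$- and $r$-panels. Put $\Pi_c=j_cE_c(e)j_c^*$.

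An $\{a,t\}$-residue $R$ is a product of two panels, and $Z$ is a $U_{\{a,t\}}$-module. The space $E_R(Z)$ is spanned by the $E_c(Z\cap(V'^\circ\otimes V'))$, with $c$ in one $a$-panel. On these subspaces $j_c$ is parallel along $t$-panels, so it is parallel on all of $E_R(Z)$. Hence, for $t$-adjacent $c,c'$, we have $\Pi_c=\Pi_{c'}$ on $E'_c(V'\ominus b)$.

Since $V'$ is minuscule, $E'$ is a sum of the systems of Lemma 3.3. So $\mathscr H$ is spanned by vectors $\eta$, each attached to a residue $F$, which have weight $\delta(\mathrm{proj}_Fc,c)^{-1}\omega_a$ at every chamber $c$.

Inside $F$ this weight is $\omega_a$. Along a minimal gallery from $\mathrm{proj}_Fc$ to $c$, it changes at every step. Since $s_t$ fixes the weights of $b$, at none of these $t$-steps is it a weight of $b$. Therefore $\Pi_c\eta$ is independent of $c$, and all $\Pi_c$ equal one projection $\Pi$.

The unitaries $j_c^*\colon\Pi\mathscr H\to\mathscr E_c$ are parallel along $a$- and $r$-panels. They are also parallel along $t$-panels, because $E_c(\phi)j_c^*=p'_c$ and $\phi|_V$ is injective. So the local system of Lemma 3.1 is trivial. ∎

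**Lemma 3.6.** *Proposition 2.5 holds for the adjoint module of $G_2$.*

*Proof.* Call the $a$-panels lines and the $r$-panels points. Let $v_3,\dots,v_{-3}$ be a weight basis of $V'$ in decreasing order, so that $b_+=v_{-2}$ and $b_-=v_{-3}$. The strings are
$$\{3,2\},\{1,0,-1\},\{-2,-3\}\ \text{ for }U_a,\qquad\{3\},\{2,1\},\{0\},\{-1,-2\},\{-3\}\ \text{ for }U_r.$$
Let $M\subseteq V'\otimes V'$ be the sum of the weight spaces whose $\alpha_a$-coefficient is at least $-2$. It is an $e$-invariant $U_r$-module.

*Step 1: embeddings.* Formula (3.3) gives isometries $j_c\colon E_c((b_-\otimes b)^\perp)\to\mathscr H$, which on $Z$ are parallel along lines. We claim that on $M$ they are parallel along points. This is known on $V'^\circ\otimes V'$.

Let $Y\cong\mathbb C\oplus V'$ be the sum of the two smallest components of $V'\otimes V'$. For $\zeta\in E(Y)$, the vector $j_c\zeta$ is the section $(E_{c'}(\phi)\zeta)_{c'}$ of $E'$. So it is independent of $c$.

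The lowest weight vector of $V'\subseteq Y$ has a non-zero component at $v_{-3}\otimes v_0$. Applying raising operators, we find $M\subseteq Y+V'^\circ\otimes V'$. The claim follows.

*Step 2: an idempotent.* By Lemmas 3.3 and 3.4,
$$\mathscr H=\bigoplus_zE'(\omega_a,z)\oplus\big(E'(o)\otimes H\big),$$
where $z$ runs over the points. All linear relations between the $\eta_z\in H$ follow from those on single lines. So by Step 1, there is a unique operator $\Pi$ on $\mathscr H$ with
$$\Pi j_c=j_cE_c(e)\tag{3.4}$$
on $E_c(v_3\otimes V')$ and $E_c(v_0\otimes V')$, for all $c$.

Now apply Lemma 1.2(2) alternately on lines, inside $Z$, and on points, inside $M$. This gives (3.4) successively on
$$v_2\otimes V',\qquad v_1\otimes V',\qquad v_{-1}\otimes V',\qquad v_{-2}\otimes V'^\circ,\qquad v_{-3}\otimes(V'\ominus b).$$
Hence $\Pi=E_\pi(e)$ on $E_\pi(Z)$ for every line $\pi$. These subspaces span $\mathscr H$, so $\Pi^2=\Pi$.

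*Step 3: self-adjointness.* We have
$$p'_c\,\Pi\,p_c'^*=E_c(\phi e\phi^*).\tag{3.5}$$
Indeed, (3.4) gives this except on $v_{-2}\otimes v_{-3}$. Both sides are parallel along points, so Lemma 1.2(2) deduces that case from $v_{-1}\otimes v_{-3}$.

Let $\pi$ be a line and $\eta\in E'_\pi(V'\ominus b)$. Then $\eta$ is in the range of $p_c'^*$ for every $c\in\pi$. By (3.5), all these $p'_c$ kill $(\Pi-\Pi^*)\eta$, so this vector is zero. Such $\eta$ span $\mathscr H$, and hence $\Pi=\Pi^*$.

*Step 4: the rank.* With respect to (3.3), we now have $\Pi=E_\pi(e)\oplus\Pi_0$ for a projection $\Pi_0$. By (3.5), the diagonal blocks of $\Pi_0$ are $0$ on $E_c(b_+\otimes b_+)$, and $1/(n_a+1)$ on $E_c(b_+\otimes b_-)\cong E_c(\mu)$.

So the rank of $\Pi_0$, which equals its trace, is the average of the numbers $\dim E_c(\mu)$, $c\in\pi$. It is also at least each of them. They are therefore all equal, and $\operatorname{rank}\Pi=\dim E_c(V)$.

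By (3.5) and the injectivity of $\phi|_V$, there are unique unitaries $g_c\colon\Pi\mathscr H\to E_c(V)$ with $E_c(\phi)g_c=p'_c$. They are parallel along points. On a line $\pi$, the vector $p_cg_c\xi$ is the $E_\pi(Z)$-component of $\xi$, so it is parallel as well. Thus each $\xi\in\Pi\mathscr H$ gives a section, with norm $\|\xi\|$ on every active panel.

Conversely, a section $\xi$ gives the section $\xi'_c=E_c(\phi)\xi_z$ of $E'$, where $z$ is the point of $c$. The assignment $\xi\mapsto\xi'\in\mathscr H$ is injective. Each $E_\pi(Z)$-component of $\xi'$ lies in $E_\pi(V^\circ)$, so $(1-\Pi)\xi'$ is orthogonal to all $E_\pi(Z)$ and vanishes. Hence $\Gamma\cong\Pi\mathscr H$. ∎

This completes the proofs of Proposition 2.5 and Theorem 2.3.

## 4. The homogeneous space of a building

**Proposition 4.1.** *For an admissible building $\mathscr B$, there is a quantum homogeneous space $A(\mathscr B)$ generated by flags indexed by $\mathscr B$, with $r$-adjacent chambers giving $r$-adjacent flags. Its simple objects are indexed by $X$, and $L^c_\nu=(\nu,c)$ for $\nu\in P^+$.*

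*Proof.* Take the systems $E^x$ on $\Omega=P$. For $V\in\mathcal C$, Theorem 2.3 applied to $\mathrm{wt}(V)$ shows that $E^{(\nu,F)}(V)=0$ unless $\nu\in\mathrm{wt}(V)$.

For a weight-preserving map $f\colon V\to V'$, put $L^c(f)=(E^x_c(f))_x$. Let
$$\mathcal M(V,V')\subseteq\bigoplus_xB\big(E^x(V),E^x(V')\big)$$
be the span of all composites of such operators.

A family of maps $E^x(V)\to E^y(V)$ commuting with all of these is a morphism of systems. The $E^x$ are simple and pairwise non-isomorphic. So the inclusion is an equality, by the double commutant theorem. In particular $\mathcal M(\mathbb C,\mathbb C)=\mathbb C$.

Every system is a direct sum of systems $E^x$. Hence a linear relation between composites of the $L^c(f)$ holds in every system, and in particular in all twists. So the rule $L^c(f)\otimes1_V=L^c(f\otimes1_V)$ is well defined.

The idempotent completion of $\mathcal M$ is therefore a connected module $C^*$-category. Its simple objects are indexed by $X$, and $x$ has multiplicity $\dim E^x_c(\nu)$ in $L^c_\nu$. We let $A(\mathscr B)$ be the associated algebra. ∎

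The objects $L^c_\rho$ are distinct, so the flags $L^c$ are distinct. By Lemma 1.3, each panel of $\mathscr B$ is an entire panel of $\mathrm{Fl}(A(\mathscr B))$, and (1.2) holds.

**Lemma 4.2.** *Put $d(\nu,F)=q^{2(\nu,\rho)}$, and extend $d$ additively to all objects. Then $d\in\ell^2(X)$ and $d(x\otimes V)=\dim_q(V)\,d(x)$. Every edge from $x$ to $y$ has cost $d(y)/d(x)$.*

*Proof.* Square summability is clear. By (1.2) and induction, $d(L^c_\nu)=q^{2(\nu,\rho)}$ for all $\nu\in P$. Then (1.1) gives the second assertion.

Summing over all $V$-edges $x\to y$, with costs $\kappa$, we obtain
$$\sum\big(d(x)^2\kappa+d(y)^2\kappa^{-1}\big)=2\dim_q(V)\,\|d\|_2^2=\sum2\,d(x)d(y).$$
So equality holds in each arithmetic-geometric mean inequality. ∎

**Lemma 4.3.** *We have $\mathrm{Fl}(A(\mathscr B))=\mathscr B$.*

*Proof.* Let $c_1$ be any flag. The projection $L^{c_1}(p_\rho)$ has trace $q^{2(\rho,\rho)}$.

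A minimal projection of $\mathrm{End}(o\otimes V_\rho)$ has range $(\nu,F)$ with $\nu\le\rho$, and has trace $q^{2(\nu,\rho)}$ by Lemma 4.2. Hence $L_\rho^{c_1}\cong(\rho,c)$ for some $c\in\mathscr B$. This object occurs once in $o\otimes V_\rho$, by Lemma 3.3. So $L^{c_1}(p_\rho)=L^c(p_\rho)$, and $c_1=c$. ∎

In particular, $A(\mathscr B)$ is *saturated*: it has a flag, and every $r$-panel has $n_r+1$ elements. We turn to the converse.

**Lemma 4.4.** *If $A$ is saturated, then for every flag $c$,*
$$\sum_\nu\dim\mathcal M(o,L^c_\nu)\,e^\nu=\prod_{\alpha>0}\frac{1-e^{-\alpha}}{1-n_\alpha e^{-\alpha}}.$$

*Proof.* Suppose that $o$ occurs in $L^c_\nu$ for some dominant $\nu\neq0$. Let $\kappa$ be the smallest cost of a $V_\nu$-loop at $o$. Then $\kappa^k$ is the cost of a $V_\lambda$-loop for some $\lambda\le k\nu$. So
$$\kappa^{-k}\le\dim_qV_\lambda\le Cq^{-2k(\nu,\rho)},$$
with $C$ independent of $k$. Thus $\kappa\geq q^{2(\nu,\rho)}=\mathrm{tr}\,L^c(p_\nu)$, and faithfulness of $\mathrm{tr}$ forces $L^c_\nu\cong o$.

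The functor $L^c(\mathbb C_\nu\otimes\,\cdot\,)$ then defines a flag $c'$ for which $L^{c'}_{-\nu}$ is simple. This contradicts (1.2), since $n_r\ge2$.

So the formula holds at dominant weights. The remaining coefficients on the left are determined recursively by (1.2). For a series $\mathbf m$ independent of $c$, this recursion says that $(e^{\alpha_r/2}-n_re^{-\alpha_r/2})\,\mathbf m$ is anti-invariant under $s_r$. The product on the right has this property, since $s_r$ permutes the positive roots other than $\alpha_r$. ∎

**Theorem 4.5.** *If $A$ is saturated, then $\mathrm{Fl}(A)$ is an admissible building, and the flags generate a copy of $A(\mathrm{Fl}(A))$ in $A$.*

*The assignments $A\mapsto\mathrm{Fl}(A)$ and $\mathscr B\mapsto A(\mathscr B)$ are mutually inverse equivalences between the following groupoids:*

- *saturated quantum homogeneous spaces generated by their flags, with equivariant isomorphisms;*
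- *admissible buildings, with type-preserving isomorphisms.*

*Proof.* Fix a flag $c_0$, and put $y=L^{c_0}_\rho$. By Frobenius reciprocity and (1.1),
$$\dim\mathcal M(y,o\otimes V_\lambda)=\sum_\gamma\dim V_\lambda[\gamma]\cdot\dim\mathcal M(L^{c_0}_{\rho-\gamma},o).$$
By Lemma 4.4, this is $1$ for $\lambda=\rho$ and $0$ for $\lambda<\rho$. So $y$ is simple. Moreover, for each flag $c$, it occurs in $L^c_\gamma$ for exactly one $\gamma\in\mathrm{wt}(V_\rho)$, and this weight is extremal. Write $\gamma=w^{-1}\rho$, and define $\delta(c_0,c)=w$.

We have $\delta(c_0,c)=1$ exactly when $L^c(p_\rho)=L^{c_0}(p_\rho)$, that is, when $c=c_0$. By (1.2), on each $r$-panel the function $\delta(c_0,\cdot)$ takes a value $w$ once, and the value $ws_r>w$ at all other chambers.

These properties show that $\delta(c,c')=s_r$ exactly when $c$ and $c'$ are distinct and $r$-adjacent. They also give the axioms of a Weyl distance [AB, Definition 5.1]. Thus $\mathscr B=\mathrm{Fl}(A)$ is an admissible building.

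For every simple $y\in\mathcal M$, the spaces $\mathcal M(y,L^c_\nu)$ form a system, by Lemma 1.3. Hence every linear relation between composites of the $L^c(f)$ which holds for $A(\mathscr B)$ also holds for $A$. This gives an equivariant $*$-homomorphism $A(\mathscr B)\to A$ respecting the flags. It preserves the invariant states, so it is injective.

Finally, a homomorphism on an algebra generated by its flags is determined by its effect on them. Together with Lemma 4.3, this proves the equivalence. ∎

**Corollary 4.6.** *Let $\mathfrak g$ be simple, with short roots of squared length $2$, and put $n=q^{-2}$.*

1. *If $n$ is a prime power, then $\mathbb G_q$ has a saturated homogeneous space. In rank at least three, this condition is also necessary.*
2. *The saturated homogeneous spaces of $SU_q(3)$ generated by their flags correspond bijectively, up to isomorphism, to the projective planes of order $n$.*

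*Proof.* In types $A$, $D$ and $E$, take the building of the Chevalley group over $\mathbb F_n$. For $B_l$, $C_l$, $F_4$ and $G_2$, take those of the Steinberg groups ${}^2A_{2l-1}(n)$, ${}^2D_{l+1}(n)$, ${}^2E_6(n)$ and ${}^3D_4(n)$ respectively. Finite thick irreducible buildings of rank at least three come from groups of Lie type [Tit], which gives necessity. Thick buildings of type $A_2$ are projective planes. ∎

## 5. More on the spaces $A(\mathscr B)$

We say that a quantum homogeneous space has *finite covolume* if there is a positive square-summable function $d$ on its simple objects with $d(x\otimes V)=\dim_q(V)\,d(x)$. For $q=1$, the space $G/H$ has this property exactly when $H$ is finite.

**Theorem 5.1.** *Let $\mathfrak g$ be simple and $\mathscr B$ admissible.*

1. *Define $\mathscr P$ by $\sum_\nu\mathscr P(\nu)e^\nu=\prod_{\alpha>0}(1-n_\alpha e^\alpha)^{-1}$. The multiplicity of $V_\lambda$ in $A(\mathscr B)$ is*
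$$\sum_{w\in W}(-1)^{\ell(w)}\,\mathscr P\big(w(\lambda+\rho)-\rho\big).$$
2. *$A(\mathscr B)$ has finite covolume, and is not induced from a proper Levi subgroup.*
3. *The von Neumann algebra $\mathscr N$ generated by $A(\mathscr B)$ in the GNS-representation of its invariant state $\varphi$ is of type III.*

*Proof.* (1) Combine (1.1), Lemma 4.4 and the Weyl character formula.

(2) Finite covolume is Lemma 4.2. It implies that the adjacency matrix $N_V$ has norm $\dim_qV$.

For a space induced from a Levi subgroup of type $J\neq I$, the action of $\mathcal C$ factors through $\mathcal C_J$. Then $\|N_V\|$ is at most the sum of the quantum dimensions $d_i$ of the $U_J$-components of $V$, computed in $\mathcal C_J$. On the other hand,
$$\dim_qV=\sum_i d_i\,\frac{t_i+t_i^{-1}}2,$$
where $t_i$ is the scalar by which $q^{2(\rho-\rho_J)}$ acts on the $i$-th component. Here $\rho_J$ is the half-sum of the positive roots of $J$. For non-trivial $V$, not all $t_i$ equal $1$, which is a contradiction.

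(3) All loops at $o$ have cost $1$. So the modular group of $\varphi$ is given by the torus elements $k^{it}$ of Appendix A.

Suppose that $\mathscr N$ has a non-zero semifinite summand, and write $\varphi=\tau(h\,\cdot)$ on it, with $\tau$ a trace. On this summand, every morphism $o\otimes V\to o\otimes V'$ intertwines $k_V\otimes h$ and $k_{V'}\otimes h$. For a projection $p\in\mathrm{End}(o\otimes V)$, the number
$$f_t(p)=(\mathrm{Tr}\otimes\tau)\big(p\,(k_V\otimes h)^{1+it}\big),\qquad t\in\mathbb R,$$
therefore depends only on the isomorphism class of the range of $p$.

Since $(\mathrm{id}\otimes\varphi)(p)$ is an intertwiner, Lemma 4.2 gives
$$|f_t(p)|\le(\mathrm{Tr}(k_V\,\cdot)\otimes\varphi)(p)=\mathrm{tr}(p)=d(p).$$
So $f_t\in\ell^2(X)$. Moreover $f_t(o)\ne0$ for small $t$, and
$$N_Vf_t=\mathrm{Tr}(k_V^{1+it})\,f_t.$$
Take $V$ self-dual and non-trivial, so that $N_V$ is bounded and self-adjoint. The eigenvalue has derivative $i\,\mathrm{Tr}(k_V\log k_V)\neq0$ at $t=0$. It is therefore not real for small $t\neq0$, a contradiction. ∎

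**Remark 5.2.** In simply laced type, the number in (1) is Lusztig's $q$-analogue of the zero weight multiplicity [Hes, Lus], evaluated at $n=q^{-2}$. By Theorem 4.5, the multiplicity space is a unitary representation of $\mathrm{Aut}(\mathscr B)$. It plays the role of the action of $W$ on $V_\lambda[0]$. For the adjoint module, its dimension is $\sum_i n^{e_i}$, where the $e_i$ are the exponents of $\mathfrak g$.

## Appendix A. Module categories

A *quantum homogeneous space* is a unital $*$-algebra $A$ with a coaction $\alpha\colon A\to\mathrm{Pol}(\mathbb G_q)\otimes A$ whose invariants are the scalars, and whose invariant functional $\varphi$ is a faithful state. With $u^V$ the unitary corepresentation on $V$, put
$$\mathcal M(o\otimes V,o\otimes V')=\big\{a\in B(V,V')\otimes A\ \big|\ (\mathrm{id}\otimes\alpha)(a)=u^{V'}_{12}\,a_{13}\,(u^V_{12})^*\big\}.$$
The idempotent completion $\mathcal M$ is a connected semisimple right $\mathcal C$-module $C^*$-category, in which $o$ is simple.

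By [DY1, Nes], every such pair $(\mathcal M,o)$ comes from a unique $A$. Equivariant unital $*$-homomorphisms correspond to module $*$-functors which fix the objects $o\otimes V$. This holds for any compact quantum group. The multiplicity of an irreducible $V$ in $A$ is $\dim\mathcal M(o,o\otimes V)$.

For simple $x$, the standard solutions of the conjugate equations give a faithful positive functional $\mathrm{tr}$ on $\mathrm{End}(x\otimes V)$. For simple $y$, consider the quadratic form $s\mapsto\mathrm{tr}(ss^*)$ on $\mathcal M(y,x\otimes V)$. Its eigenvalues are the *costs* of the *$V$-edges* from $x$ to $y$. They have the following properties [DY1, DY2].

- The costs of the edges leaving $x$ sum to $\dim_qV$.
- The $\bar V$-edges from $y$ to $x$ have the inverse costs.
- Edges for a direct sum form a disjoint union. Edges for a tensor product are paths, and their costs multiply.

It follows that the adjacency matrix $N_V$ has norm at most $\dim_qV$.

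For $SU_q(2)$, the weighted graph of $V_1$-edges determines $\mathcal M$. Every connected weighted graph without loops which has the first two properties occurs [DY2].

Finally, the costs of the loops at $o$ determine the modular group $\sigma_t$ of $\varphi$ [BDV, Section 2]. If they all equal $1$, then $(\mathrm{id}\otimes\sigma_t)(a)=k_{V'}^{-it}\,a\,k_V^{it}$ for $a$ as above. Here $k_V$ acts on $V[\nu]$ by $q^{\pm2(\nu,\rho)}$, with a fixed sign which plays no role for us.
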